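# Nekrasov's conjectures on noncommutative instantons in complex dimension at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge2$. We prove that every submodule of finite codimension in $\mathbb C[z_1,\dots,z_n]^r$ carries a unique inner product that is asymptotic to the Fock inner product and satisfies $\sum_i[Z_i^\dagger,Z_i]=n\hbar$. We also find its classical limit. For $n\ge3$ this settles two conjectures of Nekrasov recorded by Bhattacharya and Kontsevich. For $n\ge3$ we prove the converse as well, which gives a bijection between gauge classes of noncommutative instantons and points of the Quot scheme.

## 1. The problem and the results

Let $E$ be a $\mathbb C[z_1,\dots,z_n]$-module and let $Z_i$ be multiplication by $z_i$. The Hermitian Yang–Mills equation on noncommutative $\mathbb C^n$ asks for an inner product $h$ on $E$ such that
$$\sum_{i=1}^n[Z_i^\dagger,Z_i]=n\hbar,\qquad \hbar>0,\tag{1}$$
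where $\dagger$ denotes the $h$-adjoint.

Bhattacharya and Kontsevich [BK, §2.3.3] consider modules that come from *framed sheaves*. These are torsion-free coherent sheaves on $\mathbb P^n$ that are locally free outside a finite subset of $\mathbb C^n$ and are trivialized on the hyperplane at infinity. They record two informal conjectures of Nekrasov:

1. Equation (1) has a unique solution with an appropriate boundary condition at infinity.
2. As $\hbar\to0$, this solution approaches a classical Hermitian Yang–Mills metric on the locus where the sheaf is a bundle.

A related existence question appears in [AHK].

### Previous results

For $n=2$, solutions come from the deformed ADHM construction of Nekrasov and Schwarz [NS]. Furuuchi [Fu] related them to ideals.

For $n\ge3$, explicit $U(n)$-invariant solutions are known for powers of a maximal ideal (Kraus–Shigemori [KS], Nekrasov [N]), together with symmetric analogues in higher rank. See the survey [ST, §2.5].

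The gauge-theoretic approach to Donaldson–Thomas theory identifies the instanton moduli space with a Hilbert or Quot scheme ([INOV], [CSS], [ST, §2.6]). For $n\ge3$ I know of no earlier proof of this identification, of uniqueness, or of existence for a general ideal, even a general monomial ideal.

### The setting

Put $\mathcal P=\mathbb C[z_1,\dots,z_n]\otimes\mathbb C^r$. For $n\ge3$, the modules in the conjectures are exactly the submodules $E\subset\mathcal P$ of finite codimension. This is known (compare [CR]), and we recall the proof in §2.

Let $F$ be the Fock completion of $\mathcal P$. Distinct monomials are orthogonal, and $\|z^\alpha\otimes v\|^2=\hbar^{|\alpha|}\alpha!\,|v|^2$. Write $\bar E$ for the closure of $E$ in $F$. With $N$ the degree operator, put
$$D=\operatorname{dom}N^{1/2},\qquad \mathcal S=\bigcap_m\operatorname{dom}N^m .$$

**Definition.** An inner product $h$ on a module $E$ is a *solution* if $E$ is a dense subspace of $\mathcal D=\bigcap_i\operatorname{dom}Z_i^\dagger$ in the joint graph norm, and
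$$\sum_i\big(\|Z_ix\|_h^2-\|Z_i^\dagger x\|_h^2\big)=n\hbar\|x\|_h^2\qquad(x\in E).\tag{2}$$
Adjoints are taken in the completion of $E$. Thus $\sum Z_i^\dagger Z_i=\sum Z_iZ_i^\dagger+n\hbar$ holds as an identity of self-adjoint operators defined by closed forms.

For $E\subset\mathcal P$, we call $h$ *asymptotically Fock* if $h(x,y)=\langle x,Hy\rangle$, where $H$ is bounded, positive and invertible on $\bar E$, and $H-1$ is compact.

**Theorem A.** *Let $n\ge2$, and let $E\subset\mathcal P$ be a submodule of finite codimension $k$. Then $E$ has exactly one asymptotically Fock solution. It satisfies $H\ge1$, and the $j$-th largest eigenvalue of $H-1$ is at most $C(n,k)\,j^{-(n-1)/n}$.*

Let $\Xi\subset\mathbb C^n$ be the finite support of $\mathcal P/E$. For $w\notin\Xi$, the solution induces a Hermitian metric $\gamma_\hbar(w)$ on the fibre $\mathbb C^r$:
$$\langle v,\gamma_\hbar(w)v\rangle=e^{|w|^2/\hbar}\inf\{h(f,f):f\in E,\ f(w)=v\}.$$

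**Theorem B.** *The solution in Theorem A has the following properties.*

*(a) The operators $Z_i$ and $Z_i^\dagger$ preserve $\mathcal S\cap\bar E$, and (1) holds there.*

*(b) The curvatures $[Z_i^\dagger,Z_j]-\hbar\delta_{ij}$ lie in every Schatten class $S_p$ with $p>1$. In particular the Yang–Mills action is finite.*

*(c) For $w\notin\Xi$,*
$$0\le1-\gamma_\hbar(w)^{-1}\le C(n,k)\big(\hbar/\operatorname{dist}(w,\Xi)^2\big)^{n-1}.$$
*As $\hbar\to0$, the metric $\gamma_\hbar$ converges in $C^{2n-3}_{\rm loc}(\mathbb C^n\setminus\Xi)$ to the flat metric determined by the framing.*

For the converse, take $\hbar=1$. For a bounded operator $X$ on $F$, the commutators $[z_i,X]$ and $[\partial_i,X]$ and their iterates make sense as forms on $\mathcal P$. We call them the *derivatives* of $X$. Let $\mathcal W^m$ be the space of operators whose derivatives of orders $0,\dots,m$ are Hilbert–Schmidt.

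An *instanton of rank $r$ and charge $k$* consists of

- an orthogonal projection $\Pi$ on $F$ whose kernel is a $k$-dimensional subspace of $D$, and
- operators $Z_i=z_i+A_i$ on $D$ with $A_i\in\mathcal W^1$,

such that, on $\mathcal S$,
$$Z_i=\Pi Z_i\Pi,\qquad[Z_i,Z_j]=0,\qquad\sum_i[Z_i^*,Z_i]=n\Pi .$$
*Gauge equivalence* is conjugation by a unitary $u$ with $u-1$ compact and $uD=D$.

**Theorem C.** *Let $n\ge3$, and let $P$ be the projection onto $\bar E$. The map*
$$E\longmapsto\big(P,\ H^{1/2}z_iH^{-1/2}P\big)$$
*is a bijection from the complex points of $\operatorname{Quot}^k_{\mathbb C^n}(\mathcal O^{r})$ onto the gauge classes of instantons of rank $r$ and charge $k$. In particular, $U(1)$ instantons are classified by $\operatorname{Hilb}^k(\mathbb C^n)$.*

Theorem C is a statement about sets; we make no claim about scheme structures. For $n=2$ there are also framed sheaves that are not contained in the trivial one. Our existence proof does not treat them, although Proposition 3 on uniqueness applies to every module.

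### The boundary condition

The conjectures leave the boundary condition open. The tentative suggestion in [BK] is that the curvature should be trace class. This has to be changed for two reasons.

First, a condition on curvature cannot determine $h$. On $\mathcal P$, all the weights $e^{-|z-a|^2/\hbar}$ give zero curvature.

Second, the trace class condition fails for the basic instanton $E=(z_1,\dots,z_n)$. Take $\hbar=1$. In the known solution, $H$ is a scalar $h_l$ in degree $l$, with $h_{l+1}/h_l=1-\binom{l+n}{n}^{-1}$. On $z^\alpha$ with $|\alpha|=l$, the operator $[Z_1^\dagger,Z_1]-1$ has eigenvalue $(n\alpha_1/l-1)\binom{l+n}{n}^{-1}$. These eigenvalues are not absolutely summable, so the range $p>1$ in Theorem B is optimal. Since $h_l-1\asymp l^{1-n}$, the exponent in Theorem A is also optimal.

### Method

The guiding idea comes from Rosenberg's work on noncommutative tori [R]. He treats an operator equation as a nonlinear elliptic equation, applies a maximum principle at the edge of the spectrum, and then uses compactness and elliptic regularity.

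Here the space is noncompact and the equation is invariant under scaling of $h$, so the edge of the spectrum gives only the lower bound. We obtain the upper bound by summing the equation over all spectral superlevel sets of $H$. We also use King's functional [K], exhaustion by Dirichlet problems as in Simpson [S], and truncation in the manner of Stampacchia.

## 2. Preliminaries

Rescaling $z$ reduces everything to $\hbar=1$ and preserves $k$. We assume $\hbar=1$ from now on. Inner products are linear in the second variable, and $\|\cdot\|_p$ is the Schatten norm. The space $D$, with norm
$$\|x\|_D^2=\sum\|z_ix\|^2=\sum\|\partial_ix\|^2+n\|x\|^2,$$
embeds compactly in $F$.

**Framed sheaves for $n\ge3$.** Let $\mathcal E$ be a framed sheaf, $\mathcal F=\mathcal E^{**}$, and $L$ the hyperplane at infinity. Since $\mathcal F$ has depth at least 2 at closed points, the Enriques–Severi–Zariski lemma gives $H^1(\mathcal F(m))=0$ for $m\ll0$. Since $H^1(\mathcal O_L(m))=0$, every map $H^1(\mathcal F(m-1))\to H^1(\mathcal F(m))$ is onto. Hence $H^1(\mathcal F(-1))=0$, and the framing extends to a map $\mathcal O^r\to\mathcal F$.

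The degeneracy divisor of this map misses $L$, so it is empty. By reflexivity the map is an isomorphism. Thus $\mathcal E$ has finite colength in $\mathcal O^r$.

**The Weyl transform.** Put $W(\xi)=\exp\sum(\xi_iz_i-\bar\xi_i\partial_i)$, and let $\mu$ be $\pi^{-n}$ times Lebesgue measure on $\mathbb C^n$. For trace class $X$, let $\hat X(\xi)\in M_r(\mathbb C)$ be the partial trace of $XW(\xi)$. We use the following standard facts [Fo, Ch. 1].

- One has $|\hat X(\xi)|\le\|X\|_1$, where $|\cdot|$ is the Hilbert–Schmidt norm on $M_r$.
- The transform extends to a unitary map $S_2\to L^2(\mu;M_r)$.
- It turns $[z_i,\cdot]$ and $[\partial_i,\cdot]$ into multiplication by $-\bar\xi_i$ and $-\xi_i$.

The next lemma is a quantum Sobolev inequality (compare [L]). We prove it by Nash's splitting argument.

**Lemma 1.** *Let $n\ge2$ and $u\in\mathcal W^1$, and let $\sigma$ be a partial isometry of rank $j$. Then*
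$$|\operatorname{Tr}\sigma^*u|^2\le2j^{1+1/n}\sum_i\|[z_i,u]\|_2^2 .$$
*In particular, $\|u\|^2\le2\sum_i\|[z_i,u]\|_2^2$.*

*Proof.* By Cauchy–Schwarz, it suffices to bound $\int|\hat\sigma|^2|\xi|^{-2}d\mu$. We have $|\hat\sigma|\le j$ and $\int|\hat\sigma|^2d\mu=j$. Splitting at $|\xi|=R$ bounds the integral by $j^2R^{2n-2}+jR^{-2}$. Take $R^2=j^{-1/n}$. ∎

Fix $E\subset\mathcal P$ of codimension $k$. Put $V=E^\perp$, $Q=1-P$ and $D_E=D\cap\bar E$.

**Lemma 2.**

*(i) The space $V$ is a $k$-dimensional subspace of $\mathcal S$, it is invariant under the $\partial_i$, and $E=\mathcal P\cap\bar E$.*

*(ii) The module $E$ is dense in $D_E$. The joint domain of the Fock adjoints $Z_i^*$ in $\bar E$ is $D_E$, and $Z_i^*=P\partial_i$ there.*

*(iii) Put $\beta_i=Q\partial_iP$ and $\rho=\sum\beta_i^*\beta_i$. Then $\operatorname{Tr}\rho=nk$, and*
$$\sum_i\big(\|Z_ix\|^2-\|Z_i^*x\|^2\big)=n\|x\|^2+\langle x,\rho x\rangle\qquad(x\in D_E).\tag{3}$$

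*Proof.* (i) The $z_i$ act on $\mathcal P/E$ by matrices. So a functional vanishing on $E$ grows at most exponentially on monomials, and is represented by a vector of $\mathcal S$. Invariance of $V$ follows from $z_iE\subset E$.

(ii) Choose a basis $v_a$ of $V$ and polynomials $p_b$ with $\langle v_a,p_b\rangle=\delta_{ab}$. The projection $x\mapsto x-\sum\langle v_a,x\rangle p_a$ maps $\mathcal P$ onto $E$, and is bounded on both $F$ and $D$. This gives density. It also shows that if $x\mapsto\langle y,z_ix\rangle$ is bounded on $E$, then it is bounded on $\mathcal P$. That holds for all $i$ exactly when $y\in D$.

(iii) Equation (3) follows from $\|\partial_ix\|^2=\|Z_i^*x\|^2+\|\beta_ix\|^2$. Since $\|Qz_iQ\|_2=\|Q\partial_iQ\|_2=\|\partial_iQ\|_2$, we have
$$\operatorname{Tr}\rho=\sum\|Pz_iQ\|_2^2=\sum\big(\|z_iQ\|_2^2-\|\partial_iQ\|_2^2\big)=nk.\qquad∎$$

## 3. The maximum principle and uniqueness

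For a solution, (2) shows that $\mathcal D$ is also the domain of the closure of $x\mapsto(Z_ix)_i$, and that (2) extends to $\mathcal D$. We shall use the following consequence twice.

$(\ast)$ *No nonzero finite-dimensional subspace $K\subset\mathcal D$ is invariant under all the $Z_i$.*

Indeed, the compression of $Z_i^\dagger$ to such a $K$ is the adjoint of $Z_i|_K$. Summing (2) over an orthonormal basis of $K$ gives
$$n\dim K=\sum_i\big(\|Z_i|_K\|_2^2-\|Z_i^\dagger|_K\|_2^2\big)\le0 .$$

**Proposition 3.** *Let $h$ and $h'=h(\cdot,G\,\cdot)$ be solutions on a module $E$. Suppose that $G$ is bounded, positive and invertible, and that $G-1$ is compact. Then $G=1$.*

*Proof.* Write $\langle\cdot,\cdot\rangle$ for $h$. The two norms are equivalent, so the two solutions have the same space $\mathcal D$. The $h'$-adjoint of $Z_i$ is $G^{-1}Z_i^\dagger G$. Hence $G\mathcal D=\mathcal D$.

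Let $\Lambda\ge n/2$ be the self-adjoint operator of the closed form
$$\sum\|Z_ix\|^2-\tfrac n2\|x\|^2=\sum\|Z_i^\dagger x\|^2+\tfrac n2\|x\|^2$$
on $\mathcal D$. For bounded self-adjoint $X$, put
$$\Gamma_X(x)=\sum_i\big(\langle Z_ix,XZ_ix\rangle+\langle Z_i^\dagger x,XZ_i^\dagger x\rangle\big).$$
The equation for $h'$ reads
$$\sum\langle Z_ix,GZ_ix\rangle=\sum\langle Z_i^\dagger Gx,G^{-1}Z_i^\dagger Gx\rangle+n\langle x,Gx\rangle .$$
Apply the inequality $\langle a,G^{-1}a\rangle\ge2\operatorname{Re}\langle a,b\rangle-\langle b,Gb\rangle$ with $a=Z_i^\dagger Gx$ and $b=Z_i^\dagger x$. For $x\in\operatorname{dom}\Lambda$ we obtain
$$\Gamma_G(x)\ge2\operatorname{Re}\langle Gx,\Lambda x\rangle,\qquad\text{while}\qquad\Gamma_1(x)=2\langle x,\Lambda x\rangle .$$

Suppose that $\|G\|>1$. Then $X=\|G\|-G\ge0$ has a nonzero finite-dimensional kernel $K$. For $x\in K$, put $x_s=e^{-s\Lambda}x$. For $s>0$,
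$$\frac d{ds}\langle x_s,Xx_s\rangle=-2\operatorname{Re}\langle Xx_s,\Lambda x_s\rangle\le-\Gamma_X(x_s)\le0 .$$
The function $\langle x_s,Xx_s\rangle$ is nonnegative and vanishes at $s=0$. So it vanishes identically, and $\Gamma_X(x_s)=0$. Thus $x_s\in K$ and $Z_ix_s\in K$.

Since $e^{-\Lambda}$ is injective, $e^{-\Lambda}K=K$. Therefore $K\subset\mathcal D$ and $Z_iK\subset K$, which contradicts $(\ast)$. Hence $h'\le h$. Exchanging the two solutions gives equality. ∎

This proves uniqueness in Theorem A.

## 4. Existence

### Step 1. A finite-dimensional Dirichlet problem

Let $E_m\ne0$ be the space of elements of $E$ of degree at most $m$, and let $\Pi_m$ be the orthogonal projection of $\bar E$ onto it. Define operators with domain $E_m$ by
$$A_i=\Pi_mZ_i,\qquad B_i=(1-\Pi_m)Z_i,\qquad B_i'=(1-\Pi_m)Z_i^* .$$
For positive definite $X$ on $E_m$, put
$$e(X)=\sum_i\Big(\|X^{1/2}A_iX^{-1/2}\|_2^2+\|B_iX^{-1/2}\|_2^2+\|B_i'X^{1/2}\|_2^2\Big).$$
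We claim that $e(X)+n\log\det X$ attains a minimum.

If $B_1A_1^jx=0$ for $0\le j\le m$, then $z_1^{m+1}x\in E_m$, so $x=0$. Hence, for some $c>0$ independent of $X$,
$$c\|x\|^2\le\max_{0\le j\le m}\|B_1A_1^jx\|^2\le(1+e(X))^{m+1}\langle x,Xx\rangle .$$
Consequently $\log\det X\ge-c'\big(1+\log(1+e(X))\big)$. On a sublevel set of the functional, this bounds first $e(X)$, then $X^{-1}$, and then $X$. So sublevel sets are compact, which proves the claim.

A minimizer satisfies
$$\sum_i(A_i^*XA_i+B_i^*B_i)-X\sum_i(A_iX^{-1}A_i^*+B_i'^*B_i')X=nX .$$
Put $H_m=X\oplus1$ on $\bar E$. For $x,y\in E_m$, the last equation says
$$\sum_i\Big(\langle Z_iy,H_mZ_ix\rangle-\langle Z_i^*H_my,H_m^{-1}Z_i^*H_mx\rangle\Big)=n\langle y,H_mx\rangle.\tag{4}$$

### Step 2. A priori estimates

**Proposition 4.** *There are constants $M$ and $C$, depending only on $n$ and $k$, such that*
$$1\le H_m\le M,\qquad\lambda_j(H_m)-1\le Cj^{-(n-1)/n},\qquad\sum_i\|[Z_i,H_m]\|_2^2\le nkM^2 .$$
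*Here $\lambda_j$ denotes the $j$-th largest eigenvalue.*

*Proof.* Let $\nu=\dim E_m$. Choose an orthonormal basis $e_1,e_2,\ldots\in E$ of $\bar E$ with $H_me_a=\lambda_ae_a$, such that $e_1,\dots,e_\nu$ span $E_m$. Then $\lambda_a=1$ for $a>\nu$. Put
$$w_{ab}=\sum_i|\langle e_b,Z_ie_a\rangle|^2,\qquad c_{ab}=\frac{w_{ab}}{\lambda_a}+\frac{w_{ba}}{\lambda_b},\qquad\rho_a=\langle e_a,\rho e_a\rangle .$$
For $a\le\nu$, equations (4) and (3) give
$$\sum_b\Big(w_{ab}\frac{\lambda_b}{\lambda_a}-w_{ba}\frac{\lambda_a}{\lambda_b}\Big)=n,\qquad\sum_b(w_{ab}-w_{ba})=n+\rho_a .$$
These sums converge absolutely. Subtracting gives a Poisson equation on a weighted graph:
$$\sum_bc_{ab}(\lambda_a-\lambda_b)=\rho_a\qquad(a\le\nu).\tag{5}$$
The summands above are antisymmetric in $a,b$. So for every $S\subset\{1,\dots,\nu\}$,
$$\sum_{a\in S,\,b\notin S}w_{ab}\frac{\lambda_b}{\lambda_a}\ge n|S|,\qquad 0\le\sum_{a\in S,\,b\notin S}c_{ab}(\lambda_a-\lambda_b)\le nk.\tag{6}$$

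*The lower bound.* Take $S=\{a:\lambda_a<1\}$. The second part of (6) forces $c_{ab}=0$, and hence $w_{ab}=0$, for $a\in S$ and $b\notin S$. The first part then gives $S=\emptyset$. Thus $H_m\ge1$, and we may assume that $\lambda_1\ge\lambda_2\ge\cdots$.

*Consecutive eigenvalues.* Take $S=\{1,\dots,j\}$ with $j\le\nu$. For $a\le j<b$,
$$c_{ab}(\lambda_a-\lambda_b)\ge\Big(\frac{\lambda_j}{\lambda_{j+1}}-1\Big)w_{ab}\frac{\lambda_b}{\lambda_a}.$$
By (6),
$$\lambda_j/\lambda_{j+1}\le1+k/j.\tag{7}$$
This also holds trivially for $j>\nu$.

*Decay.* Fix $j$ with $\lambda_j>1$. Put $t=\min(\lambda_j-1,1)$ and $u=\min(H_m-1,t)$, with eigenvalues $u_a$. Multiply (5) by $u_a$ and sum:
$$\sum_{a<b}c_{ab}(\lambda_a-\lambda_b)(u_a-u_b)=\sum_a\rho_au_a\le nkt .$$
If $u_a>u_b$, then $\lambda_b=1+u_b$ and $\lambda_a\ge1+u_a$. In that case
$$c_{ab}(\lambda_a-\lambda_b)\ge(w_{ab}+w_{ba})\Big(1-\frac{\lambda_b}{\lambda_a}\Big)\ge\tfrac12(w_{ab}+w_{ba})(u_a-u_b).$$
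Therefore
$$\sum_i\|[Z_i,u]\|_2^2=\sum_{a,b}w_{ab}(u_a-u_b)^2\le2nkt .$$

Extend $u$ by zero on $V$. Then $[z_i,u]=[Z_i,u]P-u\beta_i^*$, and so
$$\sum_i\|[z_i,u]\|_2^2\le2nkt+\operatorname{Tr}(u\rho u)\le3nkt .$$
Apply Lemma 1 with $\sigma$ the projection onto the span of $e_1,\dots,e_j$. It gives $(jt)^2\le6nk\,t\,j^{1+1/n}$, that is,
$$\min(\lambda_j-1,1)\le6nk\,j^{-(n-1)/n}.\tag{8}$$

*The upper bound.* Let $j_0$ be the least integer exceeding $(6nk)^{n/(n-1)}$. By (8), $\lambda_{j_0}<2$. By (7),
$$\lambda_1\le M:=2\prod_{j<j_0}(1+k/j).$$
Together with (8), this proves the eigenvalue estimate.

Finally, multiply (5) by $\lambda_a-1$ and sum. This gives $\sum_{a<b}c_{ab}(\lambda_a-\lambda_b)^2\le nkM$. Since $c_{ab}\ge(w_{ab}+w_{ba})/M$, the commutator estimate follows. ∎

### Step 3. The limit

The operators $H_m^{\pm1}$ preserve $D_E$. By Proposition 4, the commutators
$$T_{i,m}=[Z_i^*,H_m],\qquad[Z_i^*,H_m^{-1}]=-H_m^{-1}T_{i,m}H_m^{-1}$$
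are uniformly bounded in $S_2$. By (3), the operators $H_m^{\pm1}$ are therefore uniformly bounded on $D_E$.

The embedding $D_E\subset\bar E$ is compact. So along a subsequence, $H_m\to H$ strongly and $T_{i,m}\to T_i$ weakly in $S_2$. Then $1\le H\le M$, $H_m^{-1}\to H^{-1}$ strongly, $H^{\pm1}$ are bounded on $D_E$, and $[Z_i^*,H]=T_i$.

The max–min values $\lambda_j$ are lower semicontinuous under strong convergence. Hence $H$ satisfies the eigenvalue estimate, and $H-1$ is compact.

Put $h=\langle\cdot,H\cdot\rangle$. By Lemma 2, the joint domain of the $h$-adjoints is $H^{-1}D_E=D_E$. On this domain
$$Z_i^\dagger=H^{-1}Z_i^*H=Z_i^*+H^{-1}T_i .$$
The joint graph norm is thus equivalent to the norm of $D$, and $E$ is dense in it.

To pass to the limit in the equation, replace $y$ by $H_m^{-1}y$ in (4). With $Z_{i,m}^\dagger=Z_i^*+H_m^{-1}T_{i,m}$, we get
$$\sum_i\big(\langle y,Z_{i,m}^\dagger Z_ix\rangle-\langle Z_i^*y,Z_{i,m}^\dagger x\rangle\big)=n\langle y,x\rangle\qquad(x,y\in E_m).$$
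Now $H_m^{-1}T_{i,m}\to H^{-1}T_i$ in the weak operator topology. Hence
$$\sum_i\big(\langle y,Z_i^\dagger Z_ix\rangle-\langle Z_i^*y,Z_i^\dagger x\rangle\big)=n\langle y,x\rangle\tag{9}$$
for $x,y\in E$, and by continuity for $y\in D_E$. Taking $y=Hx$ gives (2). This proves Theorem A. ∎

## 5. Proof of Theorem B

### An elliptic equation for $H$

By (3) and (9), $\sum[Z_i,H^{-1}T_i]=\rho$ as forms on $D_E$. Since $[Z_i,H]=-T_i^*$, it follows that
$$\sum[Z_i,T_i]=H\rho-\sum T_i^*H^{-1}T_i .$$
Put $U=(H-1)\oplus0$ on $F=\bar E\oplus V$, and $J_i=[\partial_i,U]$. With $b_i=Qz_iQ$, the block matrices are
$$z_i=\begin{pmatrix}Z_i&\beta_i^*\\0&b_i\end{pmatrix},\qquad\partial_i=\begin{pmatrix}Z_i^*&0\\\beta_i&b_i^*\end{pmatrix},\qquad J_i=\begin{pmatrix}T_i&0\\\beta_iU&0\end{pmatrix}.$$
The relation $[\partial_i,z_i]=1$ gives $\beta_iZ_i=b_i\beta_i$. Multiplying out, and extending each block by zero, we find
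$$\sum_i[z_i,[\partial_i,U]]=Y:=H\rho+\rho U-\sum_i\big(T_i^*H^{-1}T_i+T_i\beta_i^*+\beta_iT_i^*+\beta_iU\beta_i^*\big).\tag{10}$$
The operator $Y$ is trace class.

Apply $[\partial_i,\cdot]$ to (10) and take Weyl transforms. This gives $|\xi|^2\hat J_i=-\xi_i\hat Y$, so
$$\widehat{[z_j,J_i]}=\frac{\xi_i\bar\xi_j}{|\xi|^2}\hat Y,\qquad\widehat{[\partial_j,J_i]}=\frac{\xi_i\xi_j}{|\xi|^2}\hat Y.\tag{11}$$

### (a) Regularity

Suppose that all $J_i\in\mathcal W^m$, as is true for $m=0$. Since $[z_i,U]=-J_i^*$, the operators $U$ and $(1+U)^{-1}$ have bounded derivatives up to order $m+1$. Also $T_i=PJ_i$, and $Q$ and $\beta_i$ lie in every $\mathcal W^l$. The Leibniz rule gives $Y\in\mathcal W^m$. Then (11) gives $J_i\in\mathcal W^{m+1}$.

By induction, all derivatives of $U$ of positive order are Hilbert–Schmidt. The same holds for $(1+U)^s$ for every real $s$. To see this, differentiate termwise the binomial series in $1-(1+U)/M$, an operator of norm less than 1.

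Thus $H^s$ preserves $\mathcal S\cap\bar E$. Now (a) follows by polarizing (2).

### (b) Curvature

The block matrices give
$$[Z_i^*,Z_j]=\delta_{ij}+\beta_j^*\beta_i,\qquad[Z_j,T_i]=P[z_j,J_i]P-\beta_j^*\beta_iU .$$
The operator $[Z_j,H^{-1}]T_i$ is a product of two Hilbert–Schmidt operators. Hence
$$[Z_i^\dagger,Z_j]-\delta_{ij}\equiv-H^{-1}P[z_j,J_i]P\pmod{S_1}.$$
By (11), it suffices to show that the multipliers $\xi_i/|\xi|$ and $\bar\xi_i/|\xi|$ are bounded on $S_p$ for $1<p\le2$.

Macaev's theorem [GK, Ch. III] states that triangular truncation is bounded on $S_p$ for $1<p<\infty$. In the Schrödinger representation, multiplying integral kernels by $\operatorname{sgn}(x_1-y_1)$ is the multiplier $-\operatorname{sgn}\operatorname{Re}\xi_1$. So this multiplier is bounded on $S_p$.

By $U(n)$-symmetry, the multipliers $\operatorname{sgn}\operatorname{Re}\langle\eta,\xi\rangle$ with $|\eta|=1$ are uniformly bounded. Integrating them over the sphere against $\eta_i$ or $\bar\eta_i$ gives nonzero multiples of the required multipliers.

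### (c) The classical limit

In this part, constants depend only on $n$, $k$ and the order of differentiation. Let $\mathrm{ev}_w:F\to\mathbb C^r$ be evaluation at $w$, and put
$$\kappa_w=e^{-|w|^2/2}\mathrm{ev}_w^*,\qquad\tilde X(w)=\kappa_w^*X\kappa_w .$$
The maps $\kappa_w$ are isometries and tend weakly to zero as $w\to\infty$. Also $\partial_i\kappa_w=\bar w_i\kappa_w$.

The transform $X\mapsto\tilde X$ turns $[\partial_i,\cdot]$ into $\partial/\partial w_i$ and $[z_i,\cdot]$ into $-\partial/\partial\bar w_i$. Dropping the negative term $-\sum T_i^*H^{-1}T_i$ from (10), we get
$$-\tfrac14\Delta\tilde U=\tilde Y\le C\Big(\|Q\kappa_w\|+\sum_i\|\beta_i\kappa_w\|\Big).\tag{12}$$

Let $p_1,\dots,p_k$ be the points supporting the composition factors of $\mathcal P/E$. Suppose that $s=\operatorname{dist}(w,\Xi)\ge1$, and put
$$f(z)=\prod_{a=1}^k\bigg(1-\Big(\frac{\langle p_a-w,\,z-w\rangle}{|p_a-w|^2}\Big)^{2n+1}\bigg).$$
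The $a$-th factor vanishes at $p_a$. So $f\mathcal P\subset E$, and $Qf\kappa_w=0$. Therefore
$$Q\kappa_w=Q(1-f)\kappa_w,\qquad\beta_i\kappa_w=\beta_i(1-f)\kappa_w+Q(\partial_if)\kappa_w .$$
As a polynomial in $z-w$, the function $f-1$ has bounded degree and coefficients $O(s^{-2n-1})$. Also $\|(z-w)^\alpha\kappa_w\|^2=\alpha!$. So the right side of (12) is at most $C\sum_a(1+|w-p_a|)^{-2n-1}$. This bound holds trivially when $s<1$.

Since $U$ is compact, $\tilde U\to0$ at infinity. For each unit vector $v$, compare $\langle v,\tilde Uv\rangle$ with the Newtonian potential of the bound just obtained. The classical maximum principle gives $\tilde U(w)\le C(1+s)^{2-2n}$.

By the formula for the solution of least norm, $\gamma_1(w)^{-1}=\kappa_w^*H^{-1}P\kappa_w$. The operator $X=1-H^{-1}P$ satisfies $0\le X\le Q+U$. Hence
$$0\le1-\gamma_1(w)^{-1}=\tilde X(w)\le C(1+s)^{2-2n}.$$

Every derivative of $\tilde X$ satisfies a bound of the same form. Indeed, $\tilde X(w)=(X^{1/2}\kappa_w)^*X^{1/2}\kappa_w$, and $X^{1/2}\kappa_w$ is a Gaussian times an antiholomorphic function. Translate the point in question to the origin and apply Cauchy's estimates on the unit ball.

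The constants do not depend on $E$, so we may rescale. This gives the inequality in (c). It also shows that the derivatives of $1-\gamma_\hbar^{-1}$ of order $l$ are $O(\hbar^{n-1-l/2})$ locally uniformly off $\Xi$. ∎

## 6. Proof of Theorem C

The main step is a noncommutative Hartogs theorem.

**Proposition 5.** *Let $n\ge3$. Suppose that the operators $Z_i=z_i+A_i$, with $A_i\in\mathcal W^1$, commute on $\mathcal S$. Then there is a bounded operator $g$ on $F$ such that $g-1$ is compact and $gZ_ix=z_igx$ for all $x\in D$.*

*Proof.* We construct $g$ on distant coordinate hyperplanes, glue, and extend inward.

**Step 1. Estimates on a hyperplane.** Let $F'$ be the $\mathbb C^r$-valued Fock space in $z'=(z_2,\dots,z_n)$, and let $\epsilon:F\to F'$ be restriction to $z_1=0$. For $u:F\to F'$, define the forms
$$d_1u=-uz_1,\qquad d_ju=z_ju-uz_j\quad(j\ge2).$$
Note that $d_i\epsilon=0$ for all $i$.

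Let $\mathcal X$ be the completion of the finite matrices, in the monomial bases, for the norm $\|u\|_{\mathcal X}^2=\sum\|d_iu\|_2^2$. Write $u$ as a row of operators $u_l$ on $F'$, indexed by the degree in $z_1$. Lemma 1 in $n-1\ge2$ variables gives
$$\|u\|^2\le\sum_l\|u_l\|^2\le2\|u\|_{\mathcal X}^2.\tag{13}$$
Thus $\mathcal X$ is a Hilbert space of compact operators.

For $\zeta\in\mathbb C$, put
$$(\tau_\zeta f)(z)=e^{-\bar\zeta z_1}f(z_1+\zeta,z'),\qquad W_\zeta=e^{-|\zeta|^2/2}\tau_\zeta,\qquad A^\zeta=W_\zeta AW_\zeta^* .$$
The operator $W_\zeta$ is unitary, and $W_\zeta z_1=(z_1+\zeta)W_\zeta$. For every $A\in S_2$,
$$\sup_{\|u\|_{\mathcal X}\le1}\|uA^\zeta\|_2\to0\qquad(\zeta\to\infty).$$
By (13) and density, it suffices to check this when $A$ has rank one, with range spanned by some $x\in\mathcal P$. In that case it follows from
$$\zeta\,uW_\zeta x=uW_\zeta z_1x+(d_1u)W_\zeta x .$$

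Put $\theta(\zeta)^2=\sum\|\epsilon A_i^\zeta\|_2^2$. Since $\epsilon W_\zeta f=e^{-|\zeta|^2/2}f(\zeta,\cdot)$, we have $\theta\in L^2(\mathbb C)$ and $\theta\to0$ at infinity. Choose $R$ such that, for $|\zeta|>R$,
$$\sum_i\|uA_i^\zeta\|_2^2\le\tfrac14\|u\|_{\mathcal X}^2\quad(u\in\mathcal X),\qquad\theta(\zeta)\le\tfrac16.\tag{14}$$

**Step 2. Solving on a hyperplane.** Put $\nabla_iu=d_iu-uA_i^\zeta$. By (14) and a Neumann series, there is a unique $v=v(\zeta)\in\mathcal X$ such that the Hilbert–Schmidt operators $\varphi_i=\nabla_i(\epsilon+v)$ satisfy
$$\sum_i\langle d_iu,\varphi_i\rangle_{S_2}=0\qquad\text{for all }u\in\mathcal X .$$
Moreover $\|v\|_{\mathcal X}\le2\theta(\zeta)$. Since $A_i\in\mathcal W^1$, the map $\zeta\mapsto A_i^\zeta$ is $C^1$ into $S_2$. So $v$ is $C^1$ into $\mathcal X$.

We claim that $\varphi=0$. Let $d_i^*$ denote the formal adjoints on $S_2$. The choice of $v$ and the commutativity of the $Z_i$ give, as forms on polynomials,
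$$\sum_id_i^*\varphi_i=0,\qquad d_i\varphi_j-d_j\varphi_i=\varphi_jA_i^\zeta-\varphi_iA_j^\zeta .$$
We have $[d_1,d_1^*]=1$, and all other $[d_i,d_j^*]$ vanish. So for finite matrices $\psi_i$,
$$\sum_j\|\psi_j\|_{\mathcal X}^2+\|\psi_1\|_2^2=\sum_{i<j}\|d_i\psi_j-d_j\psi_i\|_2^2+\Big\|\sum_id_i^*\psi_i\Big\|_2^2.\tag{15}$$

To apply this to $\varphi$, let $\chi$ be a smooth compactly supported function equal to 1 near 0. Let $\chi_l$ multiply the $(\alpha,\beta)$ matrix entry by $\chi((|\alpha|+|\beta|)/l)$. The operators $d_i$ and $d_i^*$ shift $|\alpha|+|\beta|$ by one, with coefficients $O((1+|\alpha|+|\beta|)^{1/2})$. So their commutators with $\chi_l$ have norm $O(l^{-1/2})$ on $S_2$.

By (15), the sequence $\chi_l\varphi_j$ is Cauchy in $\mathcal X$. Hence $\varphi_j\in\mathcal X$, and (15) holds for $\varphi$. Using (14),
$$\sum_j\|\varphi_j\|_{\mathcal X}^2\le2\sum_{i,j}\|\varphi_jA_i^\zeta\|_2^2\le\tfrac12\sum_j\|\varphi_j\|_{\mathcal X}^2 .$$
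This proves the claim.

For $w=(\zeta,w')$ in $\Omega_1=\{|w_1|>R\}$, define
$$g_1(w)=\mathrm{ev}_{w'}\,(\epsilon+v(\zeta))\,\tau_\zeta:F\to\mathbb C^r .$$
Then $g_1(w)Z_i=w_ig_1(w)$ on $D$, and
$$e^{-|w|^2/2}\big(g_1(w)-\mathrm{ev}_w\big)=\kappa_{w'}^*\,v(\zeta)\,W_\zeta.\tag{16}$$
The right side has norm at most $1/2$. For fixed $\zeta$ it tends to zero as $w'\to\infty$, because $v(\zeta)$ is compact.

**Step 3. A Liouville property.** For large $|w|$, the space
$$\{y\in F:\ y\perp(Z_i-w_i)D\text{ for all }i\}$$
has dimension at most $r$. Otherwise, along a sequence $w\to\infty$, it contains unit vectors $y$ orthogonal to the range of $\kappa_w$. These satisfy $(\partial_i-\bar w_i)y=-A_i^*y$. The spectral gap of the translated number operator then gives $\sum\|A_i^*y\|^2\ge1$. But $|w_i|\,|\langle y,x\rangle|\le\|Z_ix\|$ for $x\in D$, so $y\to0$ weakly. This contradicts compactness of the $A_i$.

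Enlarge $R$ so that this dimension bound holds for $|w|>R$. We deduce the following.

(L) *Let $\ell\subset\Omega_1$ be a complex line on which $w_1$ is constant. Let $f(w):F\to\mathbb C^r$ be bounded operators, holomorphic along $\ell$, with $f(w)Z_i=w_if(w)$ on $D$. If $e^{-|w|^2/2}\|f(w)\|\to0$ at infinity on $\ell$, then $f=0$ on $\ell$.*

By (16), $g_1(w)$ has rank $r$. The dimension bound therefore gives $f(w)=c(w)g_1(w)$ for a matrix $c(w)$. Near any $w_0\in\ell$ we have $c(w)=f(w)\kappa_{w_0}(g_1(w)\kappa_{w_0})^{-1}$, so $c$ is holomorphic. By (16), $\|c(w)\|\le2e^{-|w|^2/2}\|f(w)\|$. Liouville's theorem gives $c=0$, which proves (L).

**Step 4. Gluing.** On $D$ we have $\partial_{\bar\zeta}\tau_\zeta=-z_1\tau_\zeta$. Therefore
$$\partial_{\bar\zeta}g_1(w)=\mathrm{ev}_{w'}\,(\partial_{\bar\zeta}v+d_1v)\,\tau_\zeta ,$$
and the middle factor is compact. Differentiate $g_1(w)Z_ix=w_ig_1(w)x$ for $x\in\mathcal S$. This shows that $f=\partial_{\bar\zeta}g_1$ satisfies the hypotheses of (L). Hence $g_1$ is holomorphic on $\Omega_1$.

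Construct $g_j$ on $\Omega_j=\{|w_j|>R\}$ in the same way, with a common $R$. On $\Omega_i\cap\Omega_j$, apply (L) to $g_i-g_j$ along lines parallel to a third coordinate axis. By (16), it gives $g_i=g_j$.

So for each $x\in F$, the functions $g_j(w)x$ define one holomorphic function outside a closed polydisc. By Hartogs' theorem it extends to an entire function, which we call $gx$. The maximum principle bounds $gx$ on the polydisc by a constant times $\|x\|$. Analytic continuation gives $gZ_ix=z_igx$ for $x\in D$.

Finally,
$$\int_{\Omega_1}|gx-x|^2e^{-|w|^2}d\mu=\frac1\pi\int_{|\zeta|>R}\|v(\zeta)W_\zeta x\|^2\,d^2\zeta ,$$
and the last integrand is at most $8\theta(\zeta)^2\|x\|^2$. The other $\Omega_j$ are treated in the same way. Hence $g$ is bounded on $F$.

If $x_l\to0$ weakly, these integrals tend to zero, by compactness of $v(\zeta)$ and dominated convergence. So does the integral over the polydisc. Thus $g-1$ is compact. ∎

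We now prove Theorem C. By §5(a), the data $(P,H^{1/2}z_iH^{-1/2}P)$ form an instanton, so the map is well defined.

### Surjectivity

Let $(\Pi,Z_i)$ be an instanton, and take $g$ from Proposition 5. Since
$$z_i(g-1)=(g-1)z_i+gA_i,$$
the operator $g-1$ is also compact on $D$. So $g$ is Fredholm of index zero on both $F$ and $D$. Because $D$ is dense in $F$,
$$\dim\ker(g|_D)\le\dim\ker g=\operatorname{codim}_D(D\cap gF)\le\operatorname{codim}_D(gD)=\dim\ker(g|_D).$$
Hence $\ker g\subset D$ and $gD=D\cap gF$.

If $\Pi x=0$, then $z_igx=gZ_ix=0$, so $gx=0$. The finite-dimensional space $\ker g\cap\Pi F$ is invariant under the $Z_i$, so it vanishes by the trace argument for $(\ast)$. Thus $\ker g=\ker\Pi$, and $gF$ is closed of codimension $k$.

Put $E=\mathcal P\cap gF$. It has codimension $k$ in $\mathcal P$, and it is a submodule because $E\subset gD$. By Lemma 2, $\bar E=gF$. The restriction $g_0:\Pi F\to\bar E$ of $g$ is an isomorphism, and it maps $\Pi D$ isomorphically onto $D_E$.

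Define $h(x,x)=\|g_0^{-1}x\|^2$ on $E$. The joint domain in $\Pi F$ of the adjoints of the $Z_i$ is $\Pi D$, because $Z_i=Z_i\Pi$ and the $A_i$ are bounded. The subspace $g_0^{-1}E$ is dense in $\Pi D$. Therefore $h$ is a solution.

Its operator is $H=(gg^*|_{\bar E})^{-1}$, so $h$ is asymptotically Fock. It is thus the solution of Theorem A. Extend the unitary $H^{1/2}g_0:\Pi F\to\bar E$ by any unitary $\ker\Pi\to V$. The result is a gauge equivalence from $(\Pi,Z_i)$ to the instanton of $E$.

### Injectivity

Let $u$ be a gauge equivalence from the instanton of $E$ to that of $E'$. Then
$$G=H'^{-1/2}uH^{1/2}:\bar E\to\bar E'$$
is an isomorphism that commutes with the $z_i$ on $D_E$. It differs from the inclusion $\bar E\subset F$ by a compact operator.

For $w\notin\Xi$, the kernel of $\mathrm{ev}_w$ on $E$ is $\sum(z_i-w_i)E$. So $(Gx)(w)=c(w)x(w)$ for a holomorphic matrix function $c$ on $\mathbb C^n\setminus\Xi$. We have
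$$c(w)\,\kappa_w^*P\kappa_w=\kappa_w^*GP\kappa_w .$$
Since $P-1$ and $GP-1$ are compact, $c(w)\to1$ at infinity. Liouville's theorem on lines missing $\Xi$ gives $c=1$. Hence $\bar E=\bar E'$, and $E=E'$ by Lemma 2. ∎

## References

[AHK] J. Arnlind, J. Hoppe, M. Kontsevich, *Quantum minimal surfaces*, arXiv:1903.10792.

[BK] G. Bhattacharya, M. Kontsevich, *A generalization of King's equation via noncommutative geometry*, arXiv:2003.03171.

[CR] A. Cazzaniga, A. T. Ricolfi, *Framed sheaves on projective space and Quot schemes*, Math. Z. 300 (2022).

[CSS] M. Cirafici, A. Sinkovics, R. J. Szabo, *Cohomological gauge theory, quiver matrix models and Donaldson–Thomas theory*, arXiv:0803.4188.

[Fo] G. B. Folland, *Harmonic Analysis in Phase Space*, Princeton University Press, 1989.

[Fu] K. Furuuchi, *Instantons on noncommutative $\mathbb R^4$ and projection operators*, Prog. Theor. Phys. 103 (2000).

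[GK] I. C. Gohberg, M. G. Krein, *Theory and Applications of Volterra Operators in Hilbert Space*, American Mathematical Society, 1970.

[INOV] A. Iqbal, N. Nekrasov, A. Okounkov, C. Vafa, *Quantum foam and topological strings*, JHEP 04 (2008) 011.

[K] A. D. King, *Moduli of representations of finite-dimensional algebras*, Quart. J. Math. 45 (1994).

[KS] P. Kraus, M. Shigemori, *Non-commutative instantons and the Seiberg–Witten map*, JHEP 06 (2002) 034.

[L] L. Lafleche, *On quantum Sobolev inequalities*, arXiv:2210.03013.

[N] N. Nekrasov, *Lectures on open strings, and noncommutative gauge fields*, arXiv:hep-th/0203109.

[NS] N. Nekrasov, A. Schwarz, *Instantons on noncommutative $\mathbb R^4$, and (2,0) superconformal six dimensional theory*, Comm. Math. Phys. 198 (1998).

[R] J. Rosenberg, *Noncommutative variations on Laplace's equation*, Anal. PDE 1 (2008).

[S] C. T. Simpson, *Constructing variations of Hodge structure using Yang–Mills theory and applications to uniformization*, J. Amer. Math. Soc. 1 (1988).

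[ST] R. J. Szabo, M. Tirelli, *Noncommutative instantons in diverse dimensions*, arXiv:2207.12862.
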